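\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcounter{paraga}[section]
\renewcommand{\theparaga}{{\bf\arabic{paraga}.}}
\newcommand{\paraga}{\medskip\addtocounter{paraga}{1}\noindent{\theparaga\ }}

\def\MP{\,{<\hspace{-.5em}\cdot}\,}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{\textbf{Nekhoroshev estimates with polynomial exponents\\ for generic Hamiltonians}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Nekhoroshev exponents of a generic integrable Hamiltonian with $n$ degrees of freedom are bounded below by a fixed power of $1/n$. For an open, dense and prevalent set of integrable Hamiltonians, and for every $\alpha$-Gevrey perturbation of small size $\varepsilon$, the actions of all solutions vary by at most $\varepsilon^a$ during a time $\exp(\varepsilon^{-a/\alpha})$, where $a=cn^{-40}$ and $c>0$ is an absolute constant. The analytic case $\alpha=1$ is included, and there is a corresponding result in finite differentiability. Exponents of polynomial size were known for quasi-convex Hamiltonians, whereas the exponents available for generic Hamiltonians were at best exponentially small in $n$. The proof does not use steepness. It bounds from below the number of independent conditions that a drifting solution imposes on a jet of the integrable part.
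\end{abstract}

\section{Introduction and main results}\label{s1}

\paraga Fix $n\geq 2$ and $R>0$. We write $\T^n=\R^n/(2\pi\Z)^n$, $B_R$ for the closed Euclidean ball of radius $R$ about the origin of $\R^n$, and $\mathcal D_R=\T^n\times B_R$. We study the solutions $(\theta(t),I(t))$ of a Hamiltonian
\[ H(\theta,I)=h(I)+f(\theta,I), \quad (\theta,I)\in\mathcal D_R, \]
where $f$ has small size $\varepsilon$. Nekhoroshev \cite{Nek77} proved that if $H$ is analytic and $h$ is steep, there are $a,b>0$ such that all solutions satisfy, up to constants,
\[ |I(t)-I(0)|\leq\varepsilon^b, \quad |t|\leq\exp(\varepsilon^{-a}). \]
He also proved that steepness is generic \cite{Nek73}. The strength of the estimate is governed by $a$, and a basic problem of the theory is to know how $a$ depends on $n$.

The answer is known when $h$ is quasi-convex, that is when $\nabla^2h$ is definite on the orthogonal complement of $\nabla h$. One can then take $a=1/(2n)$ (\cite{LN92}, \cite{Pos93}), and this is the correct order of magnitude (see \cite{ZZ17}). But quasi-convexity is not generic. For a steep Hamiltonian with steepness indices $\iota_1,\dots,\iota_{n-1}$, Guzzo, Chierchia and Benettin \cite{GCB16} obtained
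\begin{equation}\label{gcb}
a=\frac{1}{2n\,\iota_1\cdots\iota_{n-2}}.
\end{equation}
This is at most $2^{1-n}/n$ as soon as quasi-convexity fails at one point $I$. Indeed, there is then a unit vector $u$ orthogonal to both $\nabla h(I)$ and $\nabla^2h(I)u$. For $1\leq j\leq n-2$, it lies in a $j$-dimensional subspace orthogonal to these two vectors. The projection of $\nabla h(I+tu)$ onto this subspace is $O(t^2)$, so $\iota_j\geq 2$.

There is thus an exponential gap between the estimates for quasi-convex systems and those for generic systems. The search for nearly optimal estimates without convexity is one of the motivations given by Bounemoura for the Gevrey normal forms of \cite{Bou13}. We show here that for a generic $h$, the exponent decays only polynomially with $n$.

\paraga For $\alpha\geq1$ and $L>0$, let $G^{\alpha,L}$ be the Banach space of smooth functions, on $\mathcal D_R$ or on $B_R$, with finite norm
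\[ |f|_{\alpha,L}=\sup_{l}L^{|l|\alpha}(l!)^{-\alpha}|\partial^lf|_{C^0}. \]
The value $\alpha=1$ gives real-analytic functions. Let $\cP_D$ be the space of real polynomials of degree at most $D$ in $n$ variables. Let $T_Ih\in\cP_D$ be the Taylor polynomial of $h(I+\cdot)$ at the origin.

\begin{theorem}\label{thmstab}
There is an absolute constant $c>0$ with the following property. Let $n\geq2$ and $N\geq n^2$ be integers, and put $a=cN^{-20}$. There are an integer $D<1/a$ and a closed semi-algebraic set $\Sigma\subset\cP_D$ of codimension greater than $N$, depending only on $n$ and $N$, such that the following holds whenever
\begin{equation}\label{G}\tag{G}
T_Ih\notin\Sigma \quad \text{for all } I\in B_R.
\end{equation}
\begin{itemize}
\item[(i)] If $h\in G^{\alpha,L}$, $|f|_{\alpha,L}\leq\varepsilon$ and $\varepsilon$ is small enough, every solution with $I(0)\in B_{R/4}$ satisfies
\[ |I(t)-I(0)|\leq\varepsilon^a, \quad |t|\leq\exp(\varepsilon^{-a/\alpha}). \]
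\item[(ii)] If $h\in C^\beta$ for an integer $\beta\geq1/a$, $|f|_{C^\beta}\leq\varepsilon$ and $\varepsilon$ is small enough, the same bound holds for $|t|\leq\varepsilon^{-a\beta}$.
\end{itemize}
The thresholds on $\varepsilon$ depend only on $n,N,R,h$ and the regularity parameters.
\end{theorem}

The choice $N=n^2$ gives the result announced in the abstract.

\begin{corollary}\label{corgen}
The conclusion (i) holds with $a=cn^{-40}$ for all $h$ in an open and dense subset of $G^{\alpha,L}(B_R)$. This subset is prevalent: for every $h\in G^{\alpha,L}(B_R)$, it contains $h+P$ for Lebesgue almost every $P\in\cP_D$. The same is true of the conclusion (ii) in $C^\beta(B_R)$, for $\beta\geq 1/a$.
\end{corollary}

Some polynomial decay of $a$ is unavoidable in Theorem~\ref{thmstab}. We will see in \S\ref{s3} that all quasi-convex Hamiltonians satisfy \eqref{G}. For $n\geq3$ and $\alpha>1$, the quasi-convex examples of Herman, Marco and Sauzin \cite{MS02} show that (i) fails with any $a>1/(2(n-2))$. On the other hand, we do not expect the power $40$ to be optimal, and we do not determine the best power for a typical non-convex $h$. Our result concerns the dependence on $n$: for small $n$ the value \eqref{gcb} remains better.

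\paraga Theorem~\ref{thmstab} will be deduced from a statement about $h$ alone. Let $K\geq1$ and $r>0$, and let $\gamma$ be a continuous map from a compact interval to $B_R$. For a compact subinterval $J$, set
\[ \Lambda(J)=\mathrm{span}_\R\Big\{k\in\Z^n \;\Big|\; |k|\leq K,\ \min_{t\in J}|k\cdot\nabla h(\gamma(t))|\leq r\Big\}. \]
This is the span of the resonances met during $J$. We call $\gamma$ a \emph{$(K,r)$-resonant path} if
\[ \dist\big(\gamma(t)-\gamma(t'),\Lambda(J)\big)\leq r \quad \text{for all } J \text{ and all } t,t'\in J. \]

\begin{theorem}\label{thmgeo}
Let $n\geq2$ and $N\geq n^2$. There are integers $D$ and $\kappa$ with $N<D<\kappa\leq CN^{20}$, where $C$ is an absolute constant, and a closed semi-algebraic set $\Sigma\subset\cP_D$ of codimension greater than $N$, with the following property. If $h\in C^{D+1}(B_R)$ satisfies \eqref{G} and the integer $K$ is large enough, then every $(K,K^{-\kappa})$-resonant path has diameter at most $1/K$.
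\end{theorem}

\paraga We now relate these statements to earlier work. Estimates for steep Hamiltonians were extended to Gevrey classes by Bounemoura, Fayad and Niederman \cite{BFN16}, and to H\"older classes by Barbieri, Marco and Massetti \cite{BMM22}. Their exponents also decay at least exponentially in $n$ when quasi-convexity fails.

The study of exponents valid for a prevalent set of integrable Hamiltonians was begun by Niederman \cite{Nie07} and continued in \cite{BN12} and \cite{Bou11}. The value stated in \cite{BN12} is $a=3^{-1}(2n)^{-3n}$. In those papers $h$ is modified by a linear function. We use polynomials of higher degree, because linear functions do not suffice for an arbitrary $h$. For instance, adding a linear function to $I_1I_2$ only translates it, up to a constant, and $I_1I_2+\varepsilon\sin\theta_1$ has solutions drifting at speed $\varepsilon$.

Several ideas used below come from these works. The description of a generic condition by a semi-algebraic set of jets is Nekhoroshev's \cite{Nek73} (see Barbieri \cite{Bar24} for a modern account). The analysis of resonances along a single drifting solution appears in \cite{Nie07} and \cite{BN12}. Analytic smoothing is combined with P\"oschel's normal form in \cite{BMM22}. Our Lemma~\ref{lemder} is in the spirit of Yomdin's quantitative Sard theorem \cite{Yom83}.

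The new part is the proof of Theorem~\ref{thmgeo}. The classical argument treats each multiplicity of resonance separately, and loses a power of the scale each time. We show that, for a generic jet, these losses cannot all occur together. A long resonant path contains a finite configuration of points with many scales, which we call a tree. If the jets admitting trees had small codimension, some tree could be deformed along most variations of $h$. Such variations must satisfy certain linear conditions. A cluster of the tree consists of many smaller clusters, each with its own conditions, and we prove that most of these are independent. The number $e$ of conditions then becomes of order $e^2$, while the logarithm of the scale is divided only by a power of $e$. A polynomial range of logarithmic scales therefore gives more conditions than the codimension allows.

\paraga The paper is organized as follows. Theorem~\ref{thmstab} and Corollary~\ref{corgen} are derived from Theorem~\ref{thmgeo} in \S\ref{s2}. Theorem~\ref{thmgeo} is proved in \S\ref{s3}. Three elementary lemmas are postponed to an appendix.

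We write $x\MP y$ or $x=O(y)$ for an inequality up to a constant that may depend on $n,N,R,h$ and the regularity parameters, but not on $\varepsilon$, $K$ or the parameter $\eta$ introduced later. Such constants affect thresholds and never exponents. Norms of vectors are Euclidean, $\Pi_V$ is the orthogonal projection onto $V$, and $\lg=\log_2$.

\section{Application to stability estimates}\label{s2}

\paraga We use the Normal Form Lemma of P\"oschel \cite{Pos93}. For $U\subset\R^n$, let $U_{\varrho,\sigma}$ be the set of complex $(\theta,I)$ with $\max_i|\mathrm{Im}\,\theta_i|<\sigma$ and $\dist(I,U)<\varrho$. For a function $f$ on this set, with Fourier coefficients $f_k(I)$, put $\|f\|_{\varrho,\sigma}=\sup_I\sum_k|f_k(I)|e^{|k|_1\sigma}$.

\begin{proposition}[P\"oschel]\label{propnf}
There is $c_0=c_0(n)>0$ with the following property. Let $h$ and $f$ be real-analytic on $U_{\varrho,\sigma}$, with $h=h(I)$ and $|\nabla^2h|\leq M_0$. Let $\Lambda$ be a subspace spanned by integer vectors. Assume that $|k\cdot\nabla h(I)|\geq r/2$ for all $I\in U$ and all $k\in\Z^n\setminus\Lambda$ with $|k|_1\leq K$, and that
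\[ \varrho\leq\frac{c_0r}{M_0K}, \quad \|f\|_{\varrho,\sigma}\leq\frac{c_0r\varrho}{K}, \quad K\sigma\geq6. \]
Then there is a real-analytic symplectic embedding $\Psi:U_{\varrho/2,\sigma/6}\to U_{\varrho,\sigma}$, moving the actions by at most $\varrho/8$, such that $(h+f)\circ\Psi=h+g+f_*$. Here all the harmonics of $g$ lie in $\Lambda$, and $\|f_*\|_{\varrho/2,\sigma/6}\leq e^{-K\sigma/6}\|f\|_{\varrho,\sigma}$.
\end{proposition}

Let $\kappa$ be given by Theorem~\ref{thmgeo}, and choose $c$ so that $a=cN^{-20}\leq1/(48\kappa)$. Put
\[ K=\lfloor\varepsilon^{-1/(5\kappa)}\rfloor, \quad r=K^{-\kappa}, \]
so that $\varepsilon\leq r^5$. In case (i) let $\mu=\exp(-c_1K^{1/\alpha})$, with $c_1>0$ small and independent of $K$. In case (ii) let $\mu=K^{-\beta/3}$.

\begin{lemma}\label{lempath}
For $\varepsilon$ small enough, the actions of a solution form a $(K,r)$-resonant path on any time interval of length at most $r^4/\mu$ during which they stay in $B_{R/2}$.
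\end{lemma}

\begin{proof}
We first choose $\sigma\geq6/K$, and functions $h_K$ and $f_K$ that are real-analytic on $(B_{R/2})_{\sigma,\sigma}$, such that
\[ |\nabla^2h_K|\MP1, \quad \|f_K\|_{\sigma,\sigma}\MP\varepsilon, \quad e^{-K\sigma/6}+|h-h_K|_{C^1(B_{R/2})}+|f-f_K|_{C^1(\mathcal D_{R/2})}\MP\mu. \]
In the analytic case, take $h$ and $f$ themselves and a small fixed $\sigma$. Otherwise, multiply $h$ and $f$ by a cut-off function of the same class, equal to $1$ near $B_{R/2}$, and extend them periodically in $I$. Then expand them in Fourier series in all the variables.

In case (i), the coefficient of index $m$ is $O(\exp(-c_2|m|^{1/\alpha}))$ for some $c_2>0$, with an extra factor $\varepsilon$ for $f$. We truncate at $|m|\leq K$ and take for $\sigma$ a small multiple of $K^{1/\alpha-1}$. In case (ii), the bound is $O(|m|^{-\beta})$. We truncate at $|m|\leq\sqrt K$ and take $\sigma=K^{-1/2}$. The error is $O(K^{(2n+1-\beta)/2})$, which is $O(\mu)$ because $\beta\geq48\kappa$.

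Let $J$ be a compact subinterval. Since $K\mu=o(r)$, Proposition~\ref{propnf} applies to $h_K+f_K$ with $U=I(J)$, $\Lambda=\Lambda(J)$ and $\varrho$ a small multiple of $r/K$. As $\Psi$ moves the actions by at most $\varrho/8$, the image of the real set $\{\dist(I,U)<\varrho/4\}$ contains $\T^n\times U$. On that real set $|D\Psi|\MP1/\varrho$ by the Cauchy estimates. The inverse matrix satisfies the same bound, since $D\Psi$ is symplectic.

During $J$, the velocity of $\Psi^{-1}(\theta(t),I(t))$ therefore differs by $O(\mu/\varrho)$ from the Hamiltonian vector field of $h_K+g$. The action component of that vector field lies in $\Lambda(J)$. Hence, for $t,t'\in J$,
\[ \dist\big(I(t)-I(t'),\Lambda(J)\big)\leq\varrho/4+O(r^4/\varrho)\leq r. \qedhere \]
\end{proof}

\paraga The stability statements now follow.

\begin{proof}[Proof of Theorem~\ref{thmstab}]
By Lemma~\ref{lempath} and Theorem~\ref{thmgeo}, $|I(t)-I(0)|\leq1/K$ as long as $|t|\leq r^4/\mu$ and the actions stay in $B_{R/2}$. In particular they cannot leave $B_{R/2}$ during this time. For small $\varepsilon$ we have $K^{1/4}\geq\varepsilon^{-a}$, so $1/K\leq\varepsilon^a$. In case (i), $r^4/\mu\geq\exp(\varepsilon^{-a/\alpha})$ for small $\varepsilon$. In case (ii), $r^4/\mu=K^{\beta/3-4\kappa}\geq K^{\beta/4}\geq\varepsilon^{-a\beta}$.
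\end{proof}

\begin{proof}[Proof of Corollary~\ref{corgen}]
Condition \eqref{G} is open, because $\Sigma$ is closed and $B_R$ is compact. Given $h$, the polynomials $P$ for which $h+P$ violates \eqref{G} form the image of $\Sigma\times B_R$ under the locally Lipschitz map $(Q,I)\mapsto(Q-T_Ih)(\cdot-I)$. This image has measure zero, since $\dim\Sigma+n<\dim\cP_D$. Density follows.
\end{proof}

\section{Proof of the main result}\label{s3}

In this section we prove Theorem~\ref{thmgeo}. The basic facts on semi-algebraic sets that we use can be found in \cite{BCR98} and \cite{vdD98}. They are the Tarski--Seidenberg theorem, semi-algebraic choice, $C^1$ cell decomposition, uniform finiteness, Puiseux expansions and the inequality $\dim(\overline F\setminus F)<\dim F$.

\paraga We begin with the configurations of points on which the proof is based. For $0<\eta<1$ and an integer $s\geq0$, put
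\[ \eta_s=\eta^{2^{-s}}, \quad \text{so that } \eta_{s-1}=\eta_s^2. \]
An \emph{$\eta$-tree of height $S$} for a function $h$ consists of the following data, subject to the conditions (T1)--(T4) below.
\begin{itemize}
\item For each \emph{stage} $s\in\{1,\dots,S\}$, an integer $p_s\geq1$ with $g_s=2^{p_s}-1\leq n$.
\item For each \emph{level} $\nu=(s,i)$, $1\leq i\leq g_s$, a subspace $V_\nu\subset\R^n$ and a number $\rho_\nu\in[\eta_{s-1},\eta_s]$. Both are non-decreasing in $\nu$ for the lexicographic order. The subspaces need not be rational.
\item Points of $\R^n$ indexed by the words $(a_1,\dots,a_S)$ with $0\leq a_s\leq g_s$.
\end{itemize}
An \emph{$s$-cluster} is the set of points obtained by fixing $a_{s+1},\dots,a_S$. For $s\geq1$ it is the union of $g_s+1$ clusters of stage $s-1$, its \emph{children}, numbered by $a_s$. Given any points $y^0,\dots,y^{g_s}$ in the respective children of an $s$-cluster, we call the vectors $w_i=y^i-y^0$ \emph{chords of stage $s$ based at $y^0$}. We write
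\[ \Pi_\nu=\Pi_{V_\nu}, \quad \Lambda_s=V_{(s,g_s)}, \quad \lambda_s=1/\eta_{s+2p_s+1}. \]
The conditions are:
\begin{itemize}
\item[(T1)] $|\Pi_\nu\nabla h(y)|\leq2\rho_\nu$ for every level $\nu$ and every point $y$;
\item[(T2)] every $s$-cluster has diameter at most $\eta_s$;
\item[(T3)] all chords of stage $s$ satisfy $w_i\in V_{(s,i)}$;
\item[(T4)] all chords of stage $s$ satisfy $\big|\sum_ic_iw_i/\rho_{(s,i)}\big|\geq\lambda_s|c|$ for every $c\in\R^{g_s}$.
\end{itemize}
By (T3), an $s$-cluster lies in a translate of $\Lambda_s$. By (T4), its children are at mutual distances at least $\eta_s^2$. Since $|w_i|^2\leq\eta_{s-1}\leq\rho_{(s,i)}$, Taylor's formula, (T1) and (T4) give
\begin{equation}\label{null}
|\Pi_{(s,i)}\nabla^2h(y^0)w_i|\MP\rho_{(s,i)}\leq|w_i|/\lambda_s.
\end{equation}

We now fix
\[ S=\lceil18\lg N\rceil+C_0, \quad D=2^S+1, \quad \kappa=3n^3(8n2^S+1), \]
where the absolute integer $C_0\geq 0$ will be chosen at the end of the section. Then $N<D<\kappa\leq CN^{20}$. Let $\mathcal B$ be the set of pairs $(P,\eta)\in\cP_D\times(0,1)$ such that $P$ has an $\eta$-tree of height $S$ contained in $B_{2\eta_S}$. Representing subspaces by their orthogonal projections, we see that $\mathcal B$ is semi-algebraic. Hence
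\[ \Sigma=\{P\in\cP_D \;|\; (P,0)\in\overline{\mathcal B}\} \]
is closed and semi-algebraic.

If $P\in\Sigma$, passing to the limit in (T1) and \eqref{null} gives a unit vector $u$ with $u\cdot\nabla P(0)=0$ and $\nabla^2P(0)(u,u)=0$. So quasi-convex Hamiltonians satisfy \eqref{G}, as claimed in the introduction.

\begin{proposition}\label{proptree}
Let $h\in C^{D+1}(B_R)$, $\delta=K^{-3n^3}$, $\eta=\delta^{8n2^S}$ and $r=\delta\eta=K^{-\kappa}$. If $K$ is large enough and there is a $(K,r)$-resonant path of diameter at least $1/K$, then $(T_Ih,\eta)\in\mathcal B$ for some $I\in B_R$.
\end{proposition}

\begin{proposition}\label{propcodim}
The set $\Sigma$ has codimension greater than $N$ in $\cP_D$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thmgeo}]
Suppose that there are resonant paths of diameter greater than $1/K$ for arbitrarily large $K$. The points given by Proposition~\ref{proptree} accumulate at some $I\in B_R$, and then $T_Ih\in\Sigma$. This contradicts \eqref{G}. The bound on the codimension is Proposition~\ref{propcodim}.
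\end{proof}

\paraga We first extract a tree from a resonant path.

\begin{proof}[Proof of Proposition~\ref{proptree}]
Let $\gamma$ be the path and $\omega=\nabla h\circ\gamma$. Note that $\eta_0,\dots,\eta_S$ are integer powers of $\delta$, and $\eta_S=\delta^{8n}$.

Define a \emph{rough tree} like a tree, with four changes. The bound in (T1) is $\rho_\nu$, the bound in (T2) is $\eta_s/2$, (T3) is replaced by $\dist(w_i,V_{(s,i)})\leq r$, and (T4) holds with $2\lambda_s$. We prove the following claim by induction on $s\leq S$.

\medskip
\noindent\emph{If $\diam\gamma(J)\geq\delta\eta_s$, then $\gamma(J)$ contains a rough tree of height $s$ in which every $V_\nu$ is of the form $\Lambda(J')$ with $J'\subset J$, and every $\rho_\nu$ is an integer power of $\delta$.}
\medskip

For $s=0$ we take one point. Let $s\geq1$, and shorten $J$ so that $\diam\gamma(J)=\delta\eta_s$.

\medskip
\noindent\emph{Step 1: two observations.} Let $t_*\in J'\subset J$ and $\Lambda=\Lambda(J')$. Choose a basis of $\Lambda$ among the integer vectors that define it. Its Gram determinant is at least $1$, so the vectors of the dual basis have norm at most $K^{n-1}$. It follows that
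\begin{equation}\label{dual}
|\Pi_\Lambda\omega(t_*)|\leq nK^n\Big(r+\max_{t\in J'}|\Pi_\Lambda(\omega(t)-\omega(t_*))|\Big).
\end{equation}

Next, put $M=K^{n^2+1}$, and let $\phi$ be a continuous real function with oscillation at least $b$ on $J'$. Then there are an interval $J''\subset J'$ and $M$ subintervals $J_i\subset J''$ such that $\Lambda(J_i)=\Lambda(J'')$, and such that the intervals $\phi(J_i)$ have lengths and mutual distances at least $b(2M)^{-n-1}$. To see this, choose $M$ subintervals whose images have lengths and mutual distances at least $b/(2M)$. If one of them has a smaller space $\Lambda$ than $J'$, start again from that subinterval. This can happen at most $n$ times. We say that the $J_i$ are obtained by \emph{splitting $J'$ along $\phi$}.

\medskip
\noindent\emph{Step 2: a family of nested intervals.} The first generation is obtained by splitting $J$ along $u\cdot\gamma$, where the unit vector $u$ is chosen so that the oscillation is $\delta\eta_s$. The images have lengths and mutual distances at least $\delta^2\eta_s$.

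For each interval $J'$ of the family, put $\Lambda=\Lambda(J')$ and $\bar\rho=\max_{J'}|\Pi_\Lambda\omega|$. Give $J'$ the label $(\Lambda,\rho)$, where $\rho$ is the smallest integer power of $\delta$ with $\rho\geq\max(\bar\rho,\eta_{s-1})$. By \eqref{dual}, $\rho\leq\eta_s$. Both entries of the label are monotone under inclusion of intervals. If $\rho=\eta_{s-1}$, we declare $J'$ terminal.

Otherwise $\bar\rho>\delta\rho\geq\eta_{s-1}$. Let $t_*$ be a point where $\bar\rho$ is attained, and put $b=\bar\rho/(3nK^n)\geq r$. The maximum in \eqref{dual} is at least $2b$. So there is a subinterval containing $t_*$ on which the maximum of $|\Pi_\Lambda(\omega-\omega(t_*))|$ equals $b$. By \eqref{dual} again, the space attached to this subinterval is a proper subspace of $\Lambda$. We split the subinterval along $u\cdot\omega$, where the unit vector $u\in\Lambda$ gives oscillation at least $b$. This defines the $M$ successors of $J'$. For large $K$, their images have lengths and mutual distances at least
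\[ b(2M)^{-n-1}\geq K\delta\bar\rho\geq\delta^2\rho. \]

These bounds show that every interval $J'$ of the family has $\diam\gamma(J')>\delta\eta_{s-1}\geq r$. Hence $\Lambda(J')\neq\{0\}$. As the dimension drops at each generation, there are at most $n$ generations.

\medskip
\noindent\emph{Step 3: making the data uniform.} By induction, each terminal interval carries a rough tree of height $s-1$. Colour the interval by the data $(p_{s'},V_\nu,\rho_\nu)$ of that tree, together with its own label and the list of labels of its ancestors. The subspaces in a colour are nested, and are spanned by integer vectors of norm at most $K$. They are therefore determined by $n$ such vectors and a list of dimensions. So there are $O(K^{n^2})$ colours, which is less than $M$.

Working upwards, each non-terminal interval, and finally $J$, has two successors of the same colour. We keep these two and give it their colour. We obtain a binary family whose terminal intervals all have the same colour.

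Let $(V^1,\rho^1),\dots,(V^j,\rho^j)$ be the labels, read upwards from a terminal interval $J^0$ of this family. Thus $j\leq n$ and $\rho^1=\eta_{s-1}$. For $1\leq l\leq j$, let $J^l$ be a terminal interval equal to or descending from the retained sibling of the $l$-th interval of this line. Choose a point $y^l$ in the rough tree of $J^l$, and put
\[ w^l=y^l-y^0, \quad \omega^l=\nabla h(y^l)-\nabla h(y^0). \]
Since $\gamma$ is a resonant path, $\dist(w^l,V^l)\leq r$. By construction there are unit vectors $u_l$, with $u_l\in V^{l+1}$ for $l<j$, such that
\begin{equation}\label{tri}
|u_l\cdot\omega^l|\geq\delta^2\rho^{l+1}, \quad |u_l\cdot\omega^m|\leq2\rho^{l+1}\leq2\rho^m \quad (l<m\leq j), \qquad |u_j\cdot w^j|\geq\delta^2\eta_s.
\end{equation}

\medskip
\noindent\emph{Step 4: selecting the chords.} Let $Z$ be the matrix with columns $w^l/\rho^l$, and let $\sigma_1\geq\dots\geq\sigma_j$ be its singular values. Put $A=\nabla^2h(y^0)$. Let $\Phi$ be the bounded matrix with rows $Au_1,\dots,Au_{j-1},u_j$. We have $\omega^l=Aw^l+O(\eta_{s-1})$. By \eqref{tri}, $\Phi Z$ therefore differs by a bounded matrix from a triangular matrix $\Delta$ with
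\[ |\det\Delta|\geq\delta^{2j}\eta_s/\rho^1\geq\eta_s^{-3/4}. \]
The $m$-th singular value of $\Delta$ is $O(1+\sigma_m)$, so $\eta_s^{-3/4}\MP\prod_m(1+\sigma_m)$.

It follows that for large $K$ there is $p\geq1$ such that $g=2^p-1\leq j$ and
\[ \sigma_g\geq\eta_s^{-\frac23 4^{-p}}. \]
Otherwise, grouping the $2^p$ indices $m\in[2^p-1,2^{p+1}-2]$ would give $\prod_m(1+\sigma_m)\MP\eta_s^{-2/3}$.

Set $p_s=p$, so that $\lambda_s=\eta_s^{-\frac12 4^{-p}}$. By Lemma~\ref{lemcol}, for large $K$ there are $l_1<\dots<l_g$ such that the corresponding columns of $Z$ have least singular value at least $3\lambda_s$. Take the rough trees of $J^0,J^{l_1},\dots,J^{l_g}$ as children, and put $(V_{(s,i)},\rho_{(s,i)})=(V^{l_i},\rho^{l_i})$. Another choice of points in the children changes each column by at most $1$, so (T4) holds with $2\lambda_s$. The subspaces of the earlier stages are contained in $\Lambda(J^0)=V^1$. The remaining conditions hold by construction, and the claim is proved.

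\medskip
\noindent\emph{Step 5: from a rough tree to a tree.} The claim gives a rough tree of height $S$. Let $I$ be one of its points. Move $I$ to the origin and replace $h$ by $T_Ih$. This changes the gradient at the points by $O(\eta_S^D)=o(\eta)$.

Then, for $s=1,\dots,S$ in turn, translate the children of each $s$-cluster by vectors of size $O(r)$, so that (T3) holds for one choice of chords. It then holds for every choice, because each child already lies in a translate of $\Lambda_{s-1}$ (or is a point, if $s=1$). In total each point moves by $O(r)=o(\eta)$. The margins in the definition of a rough tree give (T1), (T2) and (T4), and the tree lies in $B_{2\eta_S}$.
\end{proof}

\paraga The rest of the section is the proof of Proposition~\ref{propcodim}. \emph{We assume from now on that $\Sigma$ has codimension at most $N$}, and we look for a contradiction.

Let $\cP$ be the space of all real polynomials in $n$ variables, with the scalar product for which the monomials are orthonormal. We write $|\cdot|$ for the associated norm and for the dual norm. Derivatives of order at most two at points of $B_{1/2}$ are uniformly bounded linear forms on $\cP$. If $\chi$ has bounded degree, then $|\chi q|\MP|\chi||q|$ for all $q\in\cP$.

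The next lemma gives trees that can be deformed. In it, $q$ is a variation of the Hamiltonian and $\xi_y(q)$ is the resulting velocity of the point $y$.

\begin{lemma}\label{lemdef}
For every small $\eta$ there are $P\in\cP_D$ with $|P|\MP1$, an $\eta$-tree of height $S$ for $P$ contained in $B_{2\eta_S}$, a subspace $\cQ\subset\cP$, and linear maps $\xi_y:\cQ\to\R^n$ indexed by the points of the tree, with the following properties. Write $\cQ_y=\ker\xi_y$ and $A_y=\nabla^2P(y)$.
\begin{itemize}
\item[(L0)] $\cQ_y$ contains all monomials of degree greater than $D$, and has codimension at most $2N$ in $\cP$.
\item[(L1)] For a chord $y^i-y^0$ of stage $s$, the map $\xi_{y^i}-\xi_{y^0}$ takes its values in $V_{(s,i)}$.
\item[(L2)] For $q\in\cQ_y$ and every level $\nu$, $|\Pi_\nu\nabla q(y)|\MP\rho_\nu|q|$.
\item[(L3)] For $q\in\cQ_y$, all levels $\nu,\nu'$, and all unit vectors $u\in V_\nu$, $v\in V_{\nu'}$,
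\[ |\nabla^2q(y)(u,v)|\MP\big(\eta+|\Pi_{\nu'}A_yu|+|\Pi_\nu A_yv|\big)|q|. \]
\end{itemize}
\end{lemma}

\begin{proof}
Let $d=\dim\Sigma$. There are finitely many possibilities for the integers $p_s$ and $\dim V_\nu$. Restricting $\mathcal B$ and $\Sigma$ accordingly, we may fix these integers without changing $d$. Choose an open ball $O\subset\cP_D$ and a linear map $\pi:\cP_D\to\R^d$ such that $\pi(\Sigma\cap O)$ has non-empty interior. Put
\[ \mathcal B'=\{(\pi P,\eta) \;|\; (P,\eta)\in\mathcal B,\ P\in O\}. \]
The boundary $F$ of $\mathcal B'$ in the half-space $\{\eta>0\}$ has dimension at most $d$. So $\overline F\cap\{\eta=0\}$ has dimension less than $d$, and there is $z_0\in\pi(\Sigma\cap O)$ with $(z_0,0)\notin\overline F$. For a small cube $U$ about $z_0$ and a small $\eta_*$, the connected set $U\times(0,\eta_*)$ meets $\mathcal B'$ and misses $F$. It is therefore contained in $\mathcal B'$.

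On $U\times(0,\eta_*)$, choose semi-algebraically a polynomial $P(z,\eta)\in O$ with $\pi P=z$, and an $\eta$-tree for it. For each point $y$ and each pair $\nu,\nu'$, choose also an orthonormal basis $(u_i)$ of $V_\nu$ such that the vectors $\Pi_{\nu'}A_yu_i$ are pairwise orthogonal. Fix $z$ such that the conclusion of Lemma~\ref{lemder} holds for all the components of
\[ P, \quad y, \quad \Pi_\nu, \quad u_i, \quad \Pi_\nu\nabla P(y), \quad \Pi_{\nu'}A_yu_i. \]

Denote by a dot the derivative with respect to $z$ in a direction $\zeta\in\R^d$. Since $\pi\dot P=\zeta$, the map $\zeta\mapsto\dot P$ is injective and $|\zeta|\MP|\dot P|$. The flag $(V_\nu)$ varies in a manifold of dimension at most $n(n-1)/2$. So the equations $\dot\Pi_\nu=0$, for all $\nu$, amount to at most that many linear conditions on $\zeta$. Let $\cQ^0$ be the space of the corresponding $\dot P$, and define $\xi_y(\dot P)=\dot y$. Let $\cQ^1$ be the span of the monomials of degree greater than $D$, and set $\xi_y=0$ on it. Put $\cQ=\cQ^0\oplus\cQ^1$.

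The codimension of $\cQ_y$ is at most $N+n(n-1)/2+n\leq2N$, which gives (L0). Differentiating (T3) gives (L1). For $q\in\cQ^1$ we have
\[ |\nabla q(y)|+|\nabla^2q(y)|\MP\eta_S^{D-1}|q|=\eta|q|. \]
It remains to prove (L2) and (L3) for $q=\dot P\in\cQ^0$ with $\dot y=0$.

For such $q$, the derivative of $\Pi_\nu\nabla P(y)$ is $\Pi_\nu\nabla q(y)$. So (L2) follows from Lemma~\ref{lemder} and (T1). For (L3), write $u=\sum c_iu_i$ and put $u'=\sum c_i\dot u_i$. Then $u'\in V_\nu$ and $|u'|\MP|q|$. Lemma~\ref{lemder} and the orthogonality of the vectors $\Pi_{\nu'}A_yu_i$ give
\[ |\Pi_{\nu'}(\nabla^2q(y)u+A_yu')|\MP|q|\sum_i|c_i||\Pi_{\nu'}A_yu_i|\MP|q||\Pi_{\nu'}A_yu|. \]
Take the scalar product with $v$, and use $v\cdot A_yu'=(\Pi_\nu A_yv)\cdot u'$.
\end{proof}

\paraga We work with the objects of Lemma~\ref{lemdef}, for a sufficiently small $\eta$. We say that \emph{$\cC(e,m,s)$ holds} if, for every $s$-cluster, there are a subset $X$ of the cluster with at most $m$ points, a point $x\in X$, and a space $W$ of linear forms on $\cP$ with $\dim W\geq e$, such that every $\ell\in W$ satisfies:
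\begin{itemize}
\item[(C1)] $\ell$ is a linear combination of first and second derivatives, at points of $X$ and in directions of $\Lambda_s$, and $\ell$ vanishes on affine functions;
\item[(C2)] $|\ell(q)|\leq\eta_s|\ell||q|$ for all $q\in\cQ_x$.
\end{itemize}
This property persists when $m$ or $s\leq S$ increases. Moreover,
\begin{equation}\label{bound}
\cC(e,m,s) \quad \text{implies} \quad e\leq2N.
\end{equation}
Indeed, if $e>2N$, then by (L0) some non-zero $\ell\in W$ vanishes on the orthogonal complement of $\cQ_x$. Then (C2) gives $|\ell|\leq\eta_s|\ell|$, which is impossible.

We will contradict \eqref{bound} by producing conditions in two ways. The first uses a single stage.

\begin{lemma}\label{lemhess}
If $s+2p_s+2\leq S$, then $\cC(g_s,1,s+2p_s+2)$ holds.
\end{lemma}

\begin{proof}
In a given cluster of stage $s+2p_s+2$, choose chords $w_i$ of stage $s$ based at a point $x$. Put $u_i=w_i/|w_i|$ and $\rho_i=\rho_{(s,i)}$. For $c\in\R^{g_s}$, define
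\[ \ell_c(q)=\sum_ic_i\frac{|w_i|}{\rho_i}\nabla^2q(x)(u_i,u_i). \]
By \eqref{null} and (L3), $|\ell_c(q)|\MP|c||q|$ on $\cQ_x$.

The form $\ell_c$ is the pairing of $\nabla^2q(x)$ with the symmetric matrix $B=\sum_ic_i\rho_i^{-1}w_i\otimes u_i$, so $|B|\MP|\ell_c|$. For each $l$ we have $Bu_l=\sum_ic_i(u_i\cdot u_l)w_i/\rho_i$, and (T4) gives $|Bu_l|\geq\lambda_s|c_l|$. Hence $\lambda_s|c|\MP|\ell_c|$.

The forms $\ell_c$ thus make up a space of dimension $g_s$, and $|\ell_c(q)|\MP\eta_{s+2p_s+1}|\ell_c||q|$ on $\cQ_x$. For small $\eta$, passing to the next stage absorbs the constant.
\end{proof}

The second way multiplies the conditions already found. It is the main step of the proof.

\begin{lemma}\label{lemmult}
Assume $\cC(e,m,s)$, and let $\tau\geq1$ be an integer. Define
\[ s_1=s+\lceil\lg m\rceil+\tau+4, \quad s_{i+1}=s_i+3p_{s_i}+4. \]
Let $j$ be the first index with $p_{s_1}+\dots+p_{s_j}\geq\tau$, and put $s^*=s_j+2p_{s_j}+3$. Assume that $s_1,\dots,s_j,s^*$ are at most $S$. Then $\cC(e^*,2^\tau m,s^*)$ holds, with
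\[ e^*=e+(2^\tau-1)(e-d), \quad d=\min\{2^\tau-1,\ \dim\Lambda_{s_j}-\dim\Lambda_s\}. \]
\end{lemma}

\begin{proof}
\emph{Step 1: the nodes.} Fix an $s^*$-cluster. Consider the $2^\tau$ words $b=(b_1,\dots,b_j)$ with $0\leq b_i\leq g_{s_i}$ for $i<j$ and $0\leq b_j<2^{\tau-p_{s_1}-\dots-p_{s_{j-1}}}$. Each word determines an $s$-cluster inside the given cluster: take $a_{s_i}=b_i$, and take the other letters with index in $(s,s^*]$ equal to $0$. Let $x_b,X_b,W_b$ be given by $\cC(e,m,s)$ for this $s$-cluster.

For $b\neq0$, let $b_i$ be the first non-zero letter. Put $\nu(b)=(s_i,b_i)$, and let $b^-$ be the word in which this letter is replaced by $0$. By (L1), $\xi_{x_b}-\xi_{x_{b^-}}$ takes its values in $V_{\nu(b)}$. Hence
\begin{equation}\label{codim}
\cQ'=\bigcap_b\cQ_{x_b} \quad \text{has codimension at most } \sum_{b\neq0}\dim V_{\nu(b)} \text{ in } \cQ_{x_0}.
\end{equation}

\medskip
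\noindent\emph{Step 2: the linear forms.} Let $E$ be the span of $\Lambda_s$ and of the vectors $x_b-x_0$. Then $\dim E\leq\dim\Lambda_s+d$. The spaces $V_{\nu(b)}\cap E^\perp$ are nested. Choose an orthonormal basis $\cK$ of the largest one that contains a basis of each of them. For $b\neq0$,
\begin{equation}\label{many}
\#(\cK\cap V_{\nu(b)})\geq\dim V_{\nu(b)}-\dim\Lambda_s-d.
\end{equation}
For $k\in\cK$, let $\nu(k)$ be the smallest of the levels $\nu(b)$ with $k\in V_{\nu(b)}$. Put
\[ \mathcal N_k=\{0\}\cup\{b\neq0 \;|\; \nu(b)\geq\nu(k)\}. \]
We consider all linear forms
\begin{equation}\label{form}
\ell(q)=\sum_b\ell_b(q)+\sum_{k\in\cK}\sum_{b\in\mathcal N_k}c_{b,k}\,k\cdot\nabla q(x_b), \qquad \ell_b(q)=\ell_b'(q)+v_b\cdot\nabla q(x_b),
\end{equation}
with parameters $\ell_b'\in W_b$, $v_b\in\Lambda_s$ and $c_{b,k}\in\R$. Since $\ell_b'$ vanishes on affine functions, $|\ell_b'|+|v_b|\MP|\ell_b|$. By (C2) and (L2),
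\begin{equation}\label{error}
|\ell(q)|\MP\Big(\eta_s\sum_b|\ell_b|+\sum_{k,b}\rho_{\nu(k)}|c_{b,k}|\Big)|q|, \quad q\in\cQ'.
\end{equation}
The next two steps bound the right-hand side in terms of $|\ell|$.

\medskip
\noindent\emph{Step 3: the coefficients $c_{b,k}$.} Fix $k\in\cK$, with $\nu(k)=(s_i,l)$. The set $\mathcal N_k$ consists of the words with $b_1=\dots=b_{i-1}=0$ and with $b_i=0$ or $b_i\geq l$. Fix $b\in\mathcal N_k$. We construct a polynomial $\chi$ equal to $1$ at $x_b$ and to $0$ at $x_{b'}$ for all other $b'\in\mathcal N_k$.

Group these $b'$ according to the last index $i'\geq i$ at which they differ from $b$, and according to their letters $b'_i,\dots,b'_{i'-1}$. There is one group with $i'=i$. For each $i'>i$ there are at most $2^{\pi_{i'}}$ groups, where $\pi_{i'}=p_{s_i}+\dots+p_{s_{i'-1}}$.

The points of a group, together with $x_b$, lie in distinct children of one $s_{i'}$-cluster. By (T4), there is an affine function equal to $1$ at $x_b$ and to $0$ on the group, of norm $O(\eta_{s_{i'}}^{-2})$. When $i'=i$, only the child $0$ and children numbered at least $l$ occur. In that case (T4) gives the better bound $O(\lambda_{s_i}^{-1}\rho_{\nu(k)}^{-1})$.

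Let $\chi$ be the product of these affine functions. Since $s_{i'}-s_i=3\pi_{i'}+4(i'-i)$, the factors with $i'>i$ contribute $O(\eta_{s_i}^{-\vartheta})$ to its norm, where
\[ \vartheta=\sum_{i'>i}2^{1-2\pi_{i'}-4(i'-i)}\leq2^{-2p_{s_i}-2}. \]
Thus $\eta_{s_i}^{-\vartheta}\leq\lambda_{s_i}^{1/2}$, and $|\chi|\MP\lambda_{s_i}^{-1/2}\rho_{\nu(k)}^{-1}$.

Now apply $\ell$ to $q(y)=\chi(y)\,k\cdot(y-x_0)$. This polynomial vanishes on $x_0+E$, which contains all the sets $X_{b'}+\Lambda_s$. So every $\ell_{b'}(q)$ is zero. Moreover $\nabla q(x_{b'})=\chi(x_{b'})k$, which is orthogonal to the other vectors of $\cK$. Therefore $\ell(q)=c_{b,k}$, and
\begin{equation}\label{coef}
\rho_{\nu(k)}|c_{b,k}|\MP\lambda_{s_i}^{-1/2}|\ell|\leq\eta_{s^*-1}|\ell|.
\end{equation}

\medskip
\noindent\emph{Step 4: the forms $\ell_b$.} Since $\rho_{\nu(k)}\geq\eta_{s_1}^2$, \eqref{coef} gives $|\sum_b\ell_b|\MP\eta_{s_1}^{-2}|\ell|$. Put $m^*=2^\tau m$. The points $x_b$ are at mutual distances at least $\eta_{s_1}^2$. The sets $X_b$ have diameter at most $\eta_s$, and $\eta_s\leq\eta_{s_1}^{16m^*}$ by the choice of $s_1$.

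By Lemma~\ref{lemcut}, for each $b$ there is a polynomial $\chi_b$ of bounded degree, with $|\chi_b|\MP\eta_{s_1}^{-6m^*}$, whose $2$-jet is that of $1$ on $X_b$ and that of $0$ on the other sets. Then $\ell_b(q)=\sum_{b'}\ell_{b'}(\chi_bq)$ for all $q$. It follows that
\begin{equation}\label{old}
\eta_s|\ell_b|\MP\eta_{s_1}^{10m^*-2}|\ell|\leq\eta_{s^*-1}|\ell|.
\end{equation}

\medskip
\noindent\emph{Step 5: the count.} By \eqref{coef} and \eqref{old}, the form $\ell$ determines its parameters. By \eqref{many}, the forms \eqref{form} therefore make up a space of dimension at least
\[ (e+\dim\Lambda_s+\#\cK)+\sum_{b\neq0}(e+\dim V_{\nu(b)}-d). \]
We require that $\ell$ vanish on affine functions. This means $\sum v_b+\sum c_{b,k}k=0$, and amounts to $\dim\Lambda_s+\#\cK$ linear conditions. We also require that $\ell$ vanish on the orthogonal complement of $\cQ'$ in $\cQ_{x_0}$. By \eqref{codim}, what remains is a space $W$ of dimension at least $e^*$.

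For $\ell\in W$, the inequalities \eqref{error}, \eqref{coef} and \eqref{old} give $|\ell(q)|\MP\eta_{s^*-1}|\ell||q|$ on all of $\cQ_{x_0}$. For small $\eta$, this implies (C2) at stage $s^*$, with $x=x_0$. Condition (C1) holds with $X=\bigcup_bX_b$.
\end{proof}

\paraga Lemma~\ref{lemmult} increases $e$ as soon as $e\geq2$. We first check that this value is reached.

\begin{lemma}\label{lemstart}
The property $\cC(e,e^2,s)$ holds for some $e$ and $s$ with $2\leq e\leq n$ and $s\leq2\lg e+14$.
\end{lemma}

\begin{proof}
If $p_s\geq2$ for some $s\leq10$, this follows from Lemma~\ref{lemhess}. So assume that $p_1=\dots=p_{10}=1$. Lemma~\ref{lemhess} gives $\cC(1,1,5)$. If $\Lambda_5=\Lambda_{10}$, apply Lemma~\ref{lemmult} with $\tau=1$. Here $s_1=10$ and $d=0$, and we obtain $\cC(2,2,15)$.

Assume now that $\Lambda_5\neq\Lambda_{10}$. In a given $15$-cluster, take a point $x$ with $a_5=a_{10}=0$, and put $A=A_x$. Normalizing chords of stages $5$ and $10$ based at $x$, we get unit vectors $u\in\Lambda_5$ and $u'\in\Lambda_{10}$. By \eqref{null},
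\[ |\Pi_{\Lambda_5}Au|+|\Pi_{\Lambda_{10}}Au'|\MP\eta_{13}. \]

If $\dist(u',\{\pm u\})\geq\eta_{14}$, let $W$ be spanned by the forms $\nabla^2q(x)(u,u)$ and $\nabla^2q(x)(u',u')$. A combination $\ell$ of them with coefficients $c,c'$ satisfies $\eta_{14}(|c|+|c'|)\MP|\ell|$.

Otherwise, $|\Pi_{\Lambda_{10}}Au|\MP\eta_{14}$. Since $\dim\Lambda_{10}>\dim\Lambda_5$, there is a unit vector $v\in\Lambda_{10}$ orthogonal to $u$ and to $A(\Lambda_5\cap u^\perp)$. Then $|\Pi_{\Lambda_5}Av|=|v\cdot Au|\MP\eta_{14}$. Let $W$ be spanned by the forms $\nabla^2q(x)(u,u)$ and $\nabla^2q(x)(u,v)$. This time $|c|+|c'|\MP|\ell|$.

In both cases, (L3) gives $|\ell(q)|\MP\eta_{14}|\ell||q|$ for $\ell\in W$ and $q\in\cQ_x$. Hence $\cC(2,1,15)$ holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propcodim}]
Suppose that $\cC(e,e^2,s)$ holds with $e\geq2$. Call an integer $\tau\geq1$ admissible if $2^\tau\leq e/2+1$. For such a $\tau$, apply Lemma~\ref{lemmult}, in which $d\leq e/2$. Apply also Lemma~\ref{lemhess} at the stage $s_j$, and write $p=p_{s_j}$. Put
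\[ e_\tau=\lceil e(2^\tau+1)/2\rceil, \quad e'=\max\{e_\tau,\ 2^p-1\}. \]
Since $2^\tau e^2\leq e_\tau^2$, we obtain $\cC(e',e'^2,s^*)$, provided the stages involved do not exceed $S$. We have $s_j-s_1=\sum_{i<j}(3p_{s_i}+4)\leq7(\tau-1)$, so
\begin{equation}\label{time}
s^*-s\leq2\lg e+8\tau+2p+1.
\end{equation}

Take first the largest admissible $\tau$, and put $G=\lg(e'/e)$. Then
\[ \tau\leq G+1, \quad \lg e\leq\tau+2\leq G+3, \quad p\leq\lg e'+1\leq2G+4. \]
Hence
\[ s^*-s\leq14\lg(e'/e)+23, \quad e'\geq\max\{3e/2,\ e^2/8\}. \]

Start from Lemma~\ref{lemstart}, and repeat this step as long as $e_\tau\leq2N$ for the largest admissible $\tau$. Since $2^p-1\leq n$, the successive values of $e$ stay at most $2N$. By the lower bound on $e'$, the number of steps is at most an absolute constant times $\lg\lg N$. We arrive at $\cC(e,e^2,s)$ with
\[ 2\leq e\leq2N, \quad s\leq14\lg e+C_1\lg\lg N, \]
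where $C_1$ is absolute, and with $e_\tau>2N$ for some admissible $\tau$.

Make a last step with the smallest such $\tau$. It satisfies $\tau\leq\lg(2N/e)+2$. By \eqref{time}, and since $p\leq\lg(n+1)$ and $n^2\leq N$,
\[ s^*\leq16\lg e+8\lg(2N/e)+2\lg(n+1)+17+C_1\lg\lg N\leq17\lg N+C_2\lg\lg N, \]
with $C_2$ absolute. Choose $C_0$ so that the right-hand side is at most $S=\lceil18\lg N\rceil+C_0$ for every $N\geq4$. The same bounds then show, step by step, that no stage used above exceeds $S$.

We have obtained $\cC(e',e'^2,s^*)$ with $e'>2N$. This contradicts \eqref{bound}, so $\Sigma$ has codimension greater than $N$.
\end{proof}

\appendix

\section{Technical estimates}

The first lemma says that, at a typical value of the parameter, a semi-algebraic estimate can be differentiated.

\begin{lemma}\label{lemder}
Let $U\subset\R^d$ be an open cube and $F:U\times(0,\eta_*)\to\R$ a semi-algebraic function. For almost every $z\in U$ there is a constant $C_z$ such that, for all small $\eta$, the function $F$ is $C^1$ near $(z,\eta)$ and
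\[ |\partial_zF(z,\eta)|\leq C_z|F(z,\eta)|. \]
\end{lemma}

\begin{proof}
The points near which $F$ is not $C^1$, and the boundary points of its zero set, form a semi-algebraic set of dimension at most $d$. Its fibre over almost every $z$ is finite, and we consider only such $z$. If $F(z,\eta)=0$ for all small $\eta$, then $\partial_zF(z,\eta)=0$ for all small $\eta$. Otherwise $F(z,\eta)\sim c\eta^\vartheta$ as $\eta\to0$, with $c\neq0$ and $\vartheta$ rational. It is enough to treat each value of $\vartheta$ separately.

Put $G=\arctan(\eta^{-\vartheta}F)$. On every line parallel to a coordinate axis, $G(\cdot,\eta)$ is piecewise monotone, with a number of pieces bounded independently of the line and of $\eta$. So $\int_U|\partial_zG|\,dz$ is bounded uniformly in $\eta$. By Fatou's lemma, $\liminf_{\eta\to0}|\partial_zG(z,\eta)|<\infty$ for almost every $z$.

For such a $z$ with exponent $\vartheta$, this gives $\liminf_{\eta\to0}\eta^{-\vartheta}|\partial_zF(z,\eta)|<\infty$. This function of $\eta$ is semi-algebraic, hence monotone near $0$. It is therefore bounded near $0$.
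\end{proof}

\begin{lemma}\label{lemcol}
Let $Z$ be a matrix with at most $n$ columns, whose $g$-th singular value $\sigma_g$ is positive. Then some $g$ of its columns form a matrix with least singular value at least $\sigma_g/n$.
\end{lemma}

\begin{proof}
Choose $g$ columns $z_1,\dots,z_g$ spanning the largest volume. Let $b$ be the smallest distance from one of them to the span $E$ of the $g-1$ others. By maximality, every column of $Z$ is within distance $b$ of $E$, so $\sigma_g\leq\sqrt n\,b$. By the definition of $b$, $|\sum c_iz_i|\geq b\max_i|c_i|\geq b|c|/\sqrt n$.
\end{proof}

The last lemma is a consequence of Hermite's interpolation formula.

\begin{lemma}\label{lemcut}
Let $X_0,X_1,\dots$ be subsets of $B_1$ with at most $m$ points in total, and let $x_b\in X_b$. Assume that $\diam X_b\leq\vartheta^2$ for all $b$, and $|x_b-x_0|\geq\vartheta$ for $b\neq0$. If $\vartheta$ is small enough, there is a polynomial $\chi$ of degree less than $3m$, with $|\chi|\leq C\vartheta^{-3m}$, whose $2$-jet is that of $1$ on $X_0$ and that of $0$ on the other sets. The threshold and the constant $C$ depend only on $n$ and $m$.
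\end{lemma}

\begin{proof}
There are $c=c(n,m)\in(0,1)$ and a unit vector $v$ with $|v\cdot(x_b-x_0)|\geq4c\vartheta$ for all $b\neq0$. Put $\Omega(z)=\prod_x(z-v\cdot x)^3$, where $x$ runs over the points of all the sets. Let $\Gamma$ be the complex circle of centre $v\cdot x_0$ and radius $2c\vartheta$, and define
\[ \chi(y)=\frac1{2\pi i}\oint_\Gamma\frac{\Omega(z)-\Omega(v\cdot y)}{z-v\cdot y}\,\frac{dz}{\Omega(z)}. \]
This is a real polynomial of degree less than $3m$. For $\vartheta\leq c$ we have $|\Omega|\geq(c\vartheta)^{3m}$ on $\Gamma$, which gives the bound on $|\chi|$.

Up to the product of $\Omega(v\cdot y)$ with an analytic function, $\chi(y)$ equals $1$ when $v\cdot y$ is inside $\Gamma$ and $0$ when it is outside. The projection of $X_0$ is inside $\Gamma$, and the projections of the other sets are outside.
\end{proof}

\begin{thebibliography}{BMM22}

\bibitem[Bar24]{Bar24} S.~Barbieri, \emph{Semi-algebraic geometry and generic Hamiltonian stability}, arXiv:2402.10707.

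\bibitem[BMM22]{BMM22} S.~Barbieri, J.-P.~Marco and J.~E.~Massetti, \emph{Analytic smoothing and Nekhoroshev estimates for H\"older steep Hamiltonians}, Comm. Math. Phys. 396 (2022).

\bibitem[BCR98]{BCR98} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[Bou11]{Bou11} A.~Bounemoura, \emph{Effective stability for Gevrey and finitely differentiable prevalent Hamiltonians}, Comm. Math. Phys. 307 (2011).

\bibitem[Bou13]{Bou13} A.~Bounemoura, \emph{Normal forms, stability and splitting of invariant manifolds I. Gevrey Hamiltonians}, Regul. Chaotic Dyn. 18 (2013).

\bibitem[BFN16]{BFN16} A.~Bounemoura, B.~Fayad and L.~Niederman, \emph{Double exponential stability of quasi-periodic motion in Hamiltonian systems}, arXiv:1601.01783.

\bibitem[BN12]{BN12} A.~Bounemoura and L.~Niederman, \emph{Generic Nekhoroshev theory without small divisors}, Ann. Inst. Fourier 62 (2012).

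\bibitem[vdD98]{vdD98} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem[GCB16]{GCB16} M.~Guzzo, L.~Chierchia and G.~Benettin, \emph{The steep Nekhoroshev's theorem}, Comm. Math. Phys. 342 (2016).

\bibitem[LN92]{LN92} P.~Lochak and A.~I.~Neishtadt, \emph{Estimates of stability time for nearly integrable systems with a quasiconvex Hamiltonian}, Chaos 2 (1992).

\bibitem[MS02]{MS02} J.-P.~Marco and D.~Sauzin, \emph{Stability and instability for Gevrey quasi-convex near-integrable Hamiltonian systems}, Publ. Math. IH\'ES 96 (2002).

\bibitem[Nek73]{Nek73} N.~N.~Nekhoroshev, \emph{Stable lower estimates for smooth mappings and for the gradients of smooth functions}, Mat. Sb. 90 (1973).

\bibitem[Nek77]{Nek77} N.~N.~Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems}, Russian Math. Surveys 32 (1977).

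\bibitem[Nie07]{Nie07} L.~Niederman, \emph{Prevalence of exponential stability among nearly integrable Hamiltonian systems}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[P\"os93]{Pos93} J.~P\"oschel, \emph{Nekhoroshev estimates for quasi-convex Hamiltonian systems}, Math. Z. 213 (1993).

\bibitem[Yom83]{Yom83} Y.~Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983).

\bibitem[ZZ17]{ZZ17} J.~Zhang and K.~Zhang, \emph{Improved stability for analytic quasi-convex nearly integrable systems and optimal speed of Arnold diffusion}, Nonlinearity 30 (2017).

\end{thebibliography}

\end{document}
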